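\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{remark}
\newtheorem{para}{\bf}[section]
\theoremstyle{plain}
\newtheorem{thm}[para]{Theorem}
\newtheorem{lemma}[para]{Lemma}
\newtheorem{cor}[para]{Corollary}
\newtheorem{prop}[para]{Proposition}

\newcommand{\Qp}{{\mathbb Q}_p}
\newcommand{\Zp}{{\mathbb Z}_p}
\newcommand{\bbB}{{\mathbb B}}
\newcommand{\bbD}{{\mathbb D}}
\newcommand{\bbH}{{\mathbb H}}
\newcommand{\fre}{{\mathfrak e}}
\newcommand{\frg}{{\mathfrak g}}
\newcommand{\frh}{{\mathfrak h}}
\newcommand{\frm}{{\mathfrak m}}
\newcommand{\frn}{{\mathfrak n}}
\newcommand{\frp}{{\mathfrak p}}
\newcommand{\frs}{{\mathfrak s}}
\newcommand{\frz}{{\mathfrak z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\gr}{{\rm gr}\,}
\newcommand{\rk}{{\rm rk}\,}
\newcommand{\Ad}{{\rm Ad}}

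\begin{document}

\title[Smith's theorem for $p$-adic Lie groups]{On Smith's theorem for $p$-adic Lie groups and the canonical dimension modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a $p$-adic Lie group with semisimple Lie algebra and let $2r$ be the dimension of its minimal coadjoint orbit. In the first part we show, for every prime $p$, that an admissible locally analytic representation of $G$ has canonical dimension zero or at least $r$, and that $r$ occurs if $G$ is compact. In the second part we use the Fargues--Fontaine curve to prove a Bernstein inequality for Iwasawa algebras in characteristic $p$. For an absolutely simple group over a $p$-adic field $F$ it gives the lower bound $[F:\Qp]\,r$ for all infinite-dimensional admissible mod $p$ and Banach representations. This is optimal for ${\rm SL}_n(F)$. We also find the optimal bound for ${\rm Sp}_{2n}(F)$ when $[F:\Qp]$ is odd.
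\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Qp\subseteq L\subseteq K$ be finite field extensions and let $G$ be a locally $L$-analytic group with Lie algebra $\frg$. An admissible locally analytic representation of $G$ over $K$ has a canonical dimension (\cite{ST}). Admissible Banach representations and admissible smooth representations in characteristic $p$ carry an invariant of the same kind, often called the Gelfand--Kirillov dimension. If $\frg$ is semisimple, small positive values do not occur. Let $r(\frg)$ be half the least dimension of a non-zero coadjoint orbit. By a theorem of Smith (\cite{Smi}), an infinite-dimensional finitely generated module over a complex semisimple Lie algebra $\frg$ has dimension at least $r(\frg)$. For split $\frg$ the same gap was established by Ardakov--Wadsley for Banach representations (\cite{AW}) and by Schmidt for locally analytic ones (\cite{Sch}). Ardakov--Johansson removed the splitness assumption (\cite{AJ}). These three results rest on localization on the flag variety, and they exclude $p=2$ and the bad primes.

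\vskip8pt

In the first part of this paper we prove Schmidt's dimension theorem without any restriction on $p$, $L$ or the form of $\frg$. For every coadmissible module $M$ over the distribution algebra $D(G,K)$ we show
\[ \dim M=0\qquad\text{or}\qquad \dim M\geq r(\frg), \]
and the value $r(\frg)$ is attained whenever $G$ is compact (Thm. \ref{thm-la}). The proof uses no localization. For extensions of the localization theorem of \cite{Sch}, which is not our subject, we refer to \cite{Ard21}.

\vskip8pt

The second part contains our main result. Let $F/\Qp$ be finite and regard ${\rm SL}_n(F)$ as a group over $\Qp$. Then $r=n-1$, whereas the functions on ${\mathbb P}^{n-1}(F)$ form a representation of dimension $(n-1)[F:\Qp]$. For Banach representations this leaves a wide interval open, and in characteristic $p$ even the bound $r$ seems not to have been known. Ardakov (\cite{Ard04}) and Timmins (\cite{Tim}) exclude dimension one for most split groups. For ${\rm GL}_2(F)$ and the quaternion units, with $p\geq3$, Zhao (\cite{Zha}) has recently shown that infinite-dimensional representations satisfying a Casimir annihilation condition have dimension exactly $[F:\Qp]$, complementing the upper bound of Sorgdrager (\cite{Sor}). The unconditional lower bound for ${\rm GL}_2(F)$ is suggested in \cite{Zha}, \S1.

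Write the semisimple $\Qp$-Lie algebra $\frg$ as a product of absolutely simple Lie algebras $\frg_i$ over fields $F_i$, and put
\[ r^\flat(\frg):=\min_i\ [F_i:\Qp]\cdot r(\frg_i). \]
We prove, for all $p$ and all such $G$, that every infinite-dimensional admissible representation $V$, either smooth over a field of characteristic $p$ or Banach over $K$, satisfies
\[ \dim V\geq r^\flat(\frg) \]
(Thm. \ref{thm-modp} and Cor. \ref{cor-banach}). In both categories the least positive dimension is therefore exactly
\[ (n-1)[F:\Qp]\qquad\text{for }{\rm SL}_n(F). \]
A refinement of the argument (Thm. \ref{thm-sp}) shows that it is exactly
\[ (2n-1)[F:\Qp]\qquad\text{for }{\rm Sp}_{2n}(F)\text{ with }[F:\Qp]\text{ odd}. \]
We do not determine the optimal constant in these two categories for a general $G$, see \ref{para-sharp}. The lower bounds hold for reductive $\frg$ as well if the centre acts by a character. Some such condition is needed: the module $D(o_L^\times,K)$ over ${\rm GL}_3(o_L)$ has dimension $1<2$. As an application, every admissible mod $p$ representation of ${\rm GL}_n(F)$ with a central character and of dimension at most $(n-1)[F:\Qp]$ has finite length.

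\vskip8pt

We indicate the method of the second part. Let $M$ be a finitely generated module over the mod $p$ Iwasawa algebra of $G$. The subgroups $G^{p^j}$ become more and more commutative as $j$ grows, and in the limit their action on $M$ defines a $G$-stable set of homomorphisms $\xi$ from $\frg$ to $1+\frm_C$, for perfectoid fields $C$ of characteristic $p$. We call this set the support of $M$. Since $1+\frm_C$ is the space of sections of $\cO(1)$ on the Fargues--Fontaine curve, $\xi$ has a coadjoint orbit at the generic point of the curve. We show that
\[ \dim M\geq\tfrac12\dim(\text{orbit of }\xi) \]
(Thm. \ref{thm-bernstein}). If $M$ were smaller, a counting argument would give a polynomial of low degree which is very small on $G\cdot\xi$. This is ruled out by a Schwarz lemma, which we reduce to one variable by means of the classification of vector bundles. The factor $[F:\Qp]$ appears because the curve remains irreducible over $F$.

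\vskip8pt

Several ideas are borrowed. The counting in the first part follows Joseph's proof of Bernstein's inequality (\cite{KL}, chap. 8) and uses his Weyl algebra attached to a long root (\cite{Jo74}). Restricting to an abelian congruence quotient and counting an orbit of characters goes back to the orbit method of Howe (\cite{How}). Schwarz lemmas in several $p$-adic variables are familiar from transcendence theory (\cite{Rob}). The choice of a generic vector in Lemma \ref{lem-small} is a standard device for locally linearly dependent operators (\cite{BS}). The passage from a dimension gap to finite length is due to Timmins (\cite{Tim}).

\section{Preliminaries on minimal orbits and dimensions}

Throughout, $p$ is an arbitrary prime and $\pi$ is a uniformizer of $o_K$.

\begin{para}\label{para-lie}
Let $\frg=\frz\oplus\frg'$ be a reductive Lie algebra in characteristic zero, with centre $\frz$ and derived algebra $\frg'\neq0$. We put $r(\frg):=r(\frg')$ and, over $\Qp$, $r^\flat(\frg):=r^\flat(\frg')$. Orbits are always taken over an algebraic closure. We recall some standard facts (\cite{CM}, chap. 4 and 6).

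Suppose $\frg$ is split simple and $r=r(\frg)$. We call the conjugates of a highest root vector {\it long root vectors}. They span $\frg$ and lie in the minimal orbit. Let $(e,h,e^-)$ be an $\mathfrak{sl}_2$-triple with $e$ a long root vector. The eigenspace of ${\rm ad}\,h$ for the eigenvalue $1$ has a basis $x_i,y_i$, $1\leq i<r$, which commutes with $e$ and satisfies
\[ [x_i,y_l]=\delta_{il}\,e,\qquad [x_i,x_l]=[y_i,y_l]=0. \]

We have $r(\mathfrak{sl}_n)=n-1$ and $r(\mathfrak{sp}_{2n})=n$. For $n\geq2$, a non-zero element of $\mathfrak{sp}_{2n}\simeq{\rm Sym}^2$ whose orbit has dimension less than $4n-2$ is a symmetric tensor of rank one. Indeed, the nilpotent orbit following the minimal one has dimension $4n-2$, and the centralizer of a non-nilpotent element lies in a proper Levi subalgebra, of codimension at least $4n-2$.
\end{para}

\begin{para}\label{para-dist}
Let $G$ be locally $L$-analytic of dimension $d$ with reductive Lie algebra $\frg$. The canonical dimension of a coadmissible module $M$ is $d-j(M)$, where $j(M)$ is the least $j$ with ${\rm Ext}^j(M,D)\neq0$ and $D$ is the distribution algebra of any compact open subgroup (\cite{ST}, \S8). Fix an $o_L$-Lie lattice $\frh_0=\frz_0\oplus\frh_0'$ in $\frz\oplus\frg'$ and shrink $G$ to a small compact open subgroup. We use the following facts.
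\begin{itemize}
\item[(D1)] There is a Fr\'echet--Stein presentation $D(G,K)=\varprojlim_m D_m$ in which $D_m$ is a crossed product of $\widehat{U(p^m\frh_0)}_K$ by a finite group. See \cite{Sch}, \S\S5--6 for odd $p$, and \cite{Ard21}, \S6.2 and \S6.5 for all $p$.
\item[(D2)] For $m\gg0$ the number $j(M)$ equals the grade of the finitely generated $\widehat{U(p^m\frh_0)}_K$-module $M_m:=D_m\otimes_{D(G,K)}M$ (\cite{ST}, Lemmas 8.4 and 8.8).
\item[(D3)] Let $\frh$ be an $o_K$-Lie lattice of rank $d$ with $[\frh,\frh]\subseteq\pi\frh$. Let $N$ be a finitely generated $\widehat{U(\frh)}_K$-module and $N^\circ\subset N$ a finitely generated $\widehat{U(\frh)}$-lattice. Then $\dim N:=d-j(N)$ is the Krull dimension of $N^\circ/\pi N^\circ$ over the polynomial ring $S(\frh/\pi\frh)$ (\cite{AW}, Thm. 3.3).
\end{itemize}
In particular, dimensions are unchanged by finite extension or restriction of scalars, and $\dim N\leq0$ if and only if $N$ is a finite-dimensional vector space.
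\end{para}

\begin{para}\label{para-iw}
Let $k$ be a field of characteristic $p$ and $G$ a compact $\Qp$-analytic group of dimension $d$. Admissible smooth representations of $G$ over $k$ are dual to finitely generated modules $M$ over $\Lambda=k[[G]]$, and again $\dim M:=d-j(M)$. This is unchanged by extending $k$ and by passing to an open subgroup. We may thus suppose that $G=\exp\frh$ for a $\Zp$-Lie lattice $\frh$ with $[\frh,\frh]\subseteq p^2\frh$. Let $u_1,\dots,u_d$ be a basis of $\frh$ and put $b_i=\exp(u_i)-1$. The ring $\Lambda$ is complete for the filtration by powers of its maximal ideal $\frm$, and
\[ \gr\Lambda=k[T_1,\dots,T_d] \]
with $T_i$ the symbol of $b_i$. Moreover, $\dim M$ is the Krull dimension of $\gr M$, so that
\begin{equation}\label{equ-growth}
\dim_k M/\frm^NM=O(N^{\dim M}).
\end{equation}
See \cite{DDMS}, Thm. 7.24 and \cite{Tim}, \S\S2--3.

The groups $G_j=\exp(p^j\frh)$ are normal in $G$ and consist of $p^j$-th powers. Hence $g-1\in\frm^{p^j}$ for $g\in G_j$. By the Campbell--Hausdorff formula, $u\mapsto\exp(p^ju)$ is a group homomorphism $\frh\to G/G_{2j}$.
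\end{para}

\section{Modules over completed enveloping algebras}\label{sect-env}

\begin{para}
In this section $\frg=\frz\oplus\frg'$ is a reductive Lie algebra over $K$ with $\frg'\neq0$ split, $r=r(\frg)$, and $\frh_0=\frz_0\oplus\frh'_0$ is a Lie lattice. Choose a basis $e^0_1,\dots,e^0_t$ of $\frg'$ which is contained in $\frh_0'$ and consists of long root vectors of the simple factors. Choose $c\geq0$ such that its $o_K$-span contains $\pi^c\frh_0'$. We fix $n\geq2c+2$ and put
\[ \frh=\pi^n\frh_0,\quad \frh'=\pi^n\frh_0',\quad e_i=\pi^ne_i^0,\quad \fre=\sum_i o_K\,\pi^{-c-1}e_i,\quad A=\widehat{U(\frh)}. \]
Then $[\frh,\frh]\subseteq\pi^n\frh'$ and $\frh'\subseteq\pi\fre\subseteq\pi^{-c}\frh'$. Hence $\fre$ is a Lie lattice in $\frg'$, and all commutators in $A$ lie in $\pi^2A$.

\begin{lemma}\label{lem-quot}
Let $N$ be a finitely generated $A_K$-module of dimension $\delta\geq1$ on which $\frz$ acts by scalars. After a finite unramified extension of $K$ there are an element $x\in\frh'$ and $A$-modules $V_a$, $a\geq1$, of finite length over $o_K$, such that
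\begin{itemize}
\item[(i)] $x$ acts bijectively on $V_a$,
\item[(ii)] $\pi^aV_a\neq0$,
\item[(iii)] $V_a$ is generated over $o_K$ by $O(a^\delta)$ elements.
\end{itemize}
\end{lemma}
\begin{proof}
The support of $N^\circ/\pi N^\circ$ has positive dimension and the central coordinates are constant on it. So it has a closed point at which some $x\in\frh'$ does not vanish. We may assume that this point is rational. Let $\frn=(\pi,z_1,\dots,z_d)$ be the corresponding maximal ideal of $A$, where $z_i$ is the $i$-th element of a basis of $\frh$ minus a scalar. Then $\frn N^\circ\neq N^\circ$.

The Rees ring $\bigoplus_i\frn^iT^i$ is generated by the noetherian ring $A[\pi T]$ and the elements $z_iT$. The commutators of the $z_iT$ with each other and with $A[\pi T]$ lie in $A[\pi T]$. Filtering by the degree in the $z_iT$, we obtain as graded ring a quotient of a polynomial ring over $A[\pi T]$. So the Rees ring is noetherian and the Artin--Rees lemma holds: there is $b\geq1$ with
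\[ \pi N^\circ\cap\frn^{i+b}N^\circ\subseteq\pi\,\frn^iN^\circ\qquad(i\geq0). \]
Put $V_a=N^\circ/\frn^{ab+1}N^\circ$. If $\pi^aN^\circ\subseteq\frn^{ab+1}N^\circ$, then cancelling $\pi$ successively gives $N^\circ\subseteq\frn N^\circ$. This proves (ii). The element $x$ is congruent modulo $\frn$ to a unit of $o_K$, whence (i). Finally, the dimension of $V_a/\pi V_a$ is a value of the Hilbert--Samuel function of $N^\circ/\pi N^\circ$ at our point, whence (iii).
\end{proof}

\begin{lemma}\label{lem-weyl}
Let $e$ be one of the $e_i$. There is a constant $c_1$ such that every $U(\frh)$-module $V$ which is generated over $o_K$ by $m\geq1$ elements is killed by $(\pi e)^\ell$ for some $\ell\leq c_1m^{1/r}$.
\end{lemma}
\begin{proof}
Let $h$ and $x_i,y_i$, $1\leq i<r'$, be as in \ref{para-lie} for the simple factor containing $e$, so that $r'\geq r$. Let $\frs$ be the span of these elements and $e$, and put $S=U(\frs\cap\frh)$ and $\tau=\pi e$. Since $[\frs\cap\frh,e]\subseteq o_Ke$, we have $\tau S=S\tau$, and $S[\tau^{-1}]=U(\frs)[e^{-1}]$. In this ring put
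\[ Q_i=y_i,\quad P_i=e^{-1}x_i\quad(1\leq i<r'),\qquad Q_0=e,\quad P_0=\tfrac12e^{-1}\Big(h-\sum_{i\geq1}Q_iP_i\Big). \]
The element in brackets commutes with $P_i$ and $Q_i$ for $i\geq1$, and its commutator with $e$ is $2e$. Hence $[P_i,Q_l]=\delta_{il}$ and $[P_i,P_l]=[Q_i,Q_l]=0$ for $0\leq i,l<r'$. Choose $b$ such that all $P_i,Q_i$ lie in $\tau^{-b}S$.

Let $J$ be the annihilator of $V$ in $S$ and put $J_i=\tau^{-i}J\tau^{-i}$. The $J_i$ increase, and left or right multiplication by any $P_l$ or $Q_l$ maps $J_i$ into $J_{i+b}$. Let $q$ be minimal with $\binom{q+2r'}{2r'}>m^2$, so that $q=O(m^{1/r})$. The elements $\tau^{bq}Q^\alpha P^\beta$ with $|\alpha|+|\beta|\leq q$ lie in $S$, and ${\rm End}_{o_K}(V)$ is generated by $m^2$ elements. So there is
\[ f=\sum_{|\alpha|+|\beta|\leq q}c_{\alpha\beta}Q^\alpha P^\beta\in J_{bq} \]
with all $c_{\alpha\beta}\in o_K$ and at least one $c_{\alpha\beta}$ a unit.

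On ordered monomials the maps $[P_i,\cdot\,]$ and $[\,\cdot,Q_i]$ are the partial derivatives in $Q_i$ and $P_i$, and $E=\sum_i\big(Q_i[P_i,\cdot\,]+[\,\cdot,Q_i]P_i\big)$ is the Euler operator. Apply to $f$ first $\partial_Q^\alpha\partial_P^\beta$, where $c_{\alpha\beta}$ is a unit, and then $\prod_{l=1}^q(E-l)$. We find $q!\,\alpha!\,\beta!\in J_{4bq}$, so that $(q!)^2\tau^{8bq}\in J$. Since $q!$ divides $p^q$ in $\Zp$, and $p$ divides a fixed power of $\tau$ in $S$, the lemma follows.
\end{proof}

\begin{prop}\label{prop-env}
Let $N$ be a finitely generated $A_K$-module on which $\frz$ acts by scalars. If $\dim N\geq1$, then $\dim N\geq r$.
\end{prop}
\begin{proof}
Let $\delta$, $x$ and $V_a$ be as in Lemma \ref{lem-quot}. By Lemma \ref{lem-weyl} there is $1\leq\ell=O(a^{\delta/r})$ such that each $e_i^\ell$ kills the $A$-module $V'=\pi^\ell V_a$. Put $\ell'=(c+1)t\ell$. As $x\in\pi\fre$, the Poincar\'e--Birkhoff--Witt theorem for $\fre$ gives an identity
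\[ \pi^{c\ell'}x^{\ell'}=\sum_{|\alpha|\leq\ell'}c_\alpha\,\pi^{(c+1)(\ell'-|\alpha|)}\,e_1^{\alpha_1}\cdots e_t^{\alpha_t},\qquad c_\alpha\in o_K, \]
in $U(\frh)$. A term with some $\alpha_i\geq\ell$ kills $V'$. In every other term $|\alpha|<t\ell$, so the exponent of $\pi$ exceeds $c\ell'$. Since $x$ is bijective on $V'$, we obtain $\pi^{c\ell'}V'\subseteq\pi^{c\ell'+1}V'$, and so $\pi^{\ell+c\ell'}V_a=0$. Therefore $a<\ell+c\ell'=O(a^{\delta/r})$. Letting $a\to\infty$ gives $\delta\geq r$.
\end{proof}
\end{para}

\section{An application of the Fargues--Fontaine curve}\label{sect-ff}

\begin{para}\label{para-ff}
Let $C$ be a complete algebraically closed field of characteristic $p$ with a real valuation $v$ such that $1\in v(C^\times)$. Let $\frm_C\subset o_C$ be the maximal ideal. Let $X$ be the Fargues--Fontaine curve attached to $C$ and $\Qp$, and $\cK$ its function field. We need the following results (\cite{FF}, chap. 4, 6 and 8, and \cite{FS}, \S II.2).
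\begin{itemize}
\item[(F1)] For every finite extension $F/\Qp$ the scheme $X_F=X\otimes_{\Qp}F$ is integral, noetherian and regular of dimension one, with $H^0(X_F,\cO)=F$. Its closed points have degree one, and its Picard group is generated by a line bundle $\cO_F(1)$ of degree one. The pull-back of $\cO(1)$ is $\cO_F([F:\Qp])$. For $a\geq1$ every section of $\cO_F(a)$ is a product of $a$ sections of $\cO_F(1)$.
\item[(F2)] Every vector bundle on $X$ is a direct sum of the stable bundles $\cO(\lambda)$ of slope $\lambda\in\mathbb Q$. Slopes add in tensor products. We have $H^0(\cO(\lambda))=0$ for $\lambda<0$ and $H^1(\cO(\lambda))=0$ for $\lambda\geq0$.
\item[(F3)] The space $H^0(X_F,\cO_F(1))$ is $\frm_C$ with a Lubin--Tate group law for $F$. In particular, $\bbH_h:=H^0(X,\cO(1/h))$ is $\frm_C$ with a formal group law for which multiplication by $p$ is $x\mapsto x^{p^h}$.
\end{itemize}
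The identifications in (F1) and (F3) are functorial when $C$ is replaced by a variable perfectoid algebra over $\overline{\mathbb F}_p$. For $\bbH:=\bbH_1$ we use the group law $x+y+xy$.

Fix $s\geq1$. By a {\it Lubin--Tate map} we mean the $\Qp$-linear map $\iota:\bbH_h\to\bbH^s$ induced by a morphism $\cO(1/h)\to\cO(1)^s$. By functoriality it comes from a morphism of perfectoid open discs. Its coordinates are therefore series in the powers $x^e$, $e\in\mathbb Z[1/p]_{\geq0}$, with coefficients in $o_C$, which converge uniformly on closed subdiscs. For $j\geq0$ put
\[ \bbD_j=\{x\in\bbH_h: v(x)\geq p^{hj}\},\qquad \bbB_j=\{y\in\bbH^s: v(y_i)\geq p^j\text{ for all }i\}. \]
These are $\Zp$-submodules with $\bbD_j=p^j\bbD_0$ and $\bbB_j=p^j\bbB_0$. Their cosets are the usual closed discs and polydiscs of the same radius. By quasi-compactness of a closed disc, $\iota(\bbD_0)\subseteq p^{-c}\bbB_0$ for some $c$. From now on sums of subsets and multiples of points refer to the vector space structures.
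\end{para}

\begin{para}
For a polynomial $P\in o_C[y_1,\dots,y_s]$ and a non-empty set $Y\subseteq\bbH^s$ put $v_Y(P)=\inf_{y\in Y}v(P(y))$. For $0<\theta\leq1$ we write
\[ Y\succ_\theta Y'\qquad\text{if}\qquad v_{Y'}(P)\geq\theta\,v_Y(P)\ \text{ for all }P. \]
This relation is transitive, with the constants multiplying. Translations and multiplication by $p$ are polynomial maps over $o_C$. Hence $Y\succ_\theta Y'$ implies $pY\succ_\theta pY'$, and $Y+Z\succ_\theta Y'+Z$ for every non-empty $Z$. We also recall that
\begin{equation}\label{equ-gauss}
v_{\bbB_j}\Big(\sum_\alpha c_\alpha y^\alpha\Big)=\min_\alpha\big(v(c_\alpha)+p^j|\alpha|\big).
\end{equation}

Let $W\subset\bbH_h$ be a subspace of dimension $h$. The $\Zp$-module $W\cap\bbD_0$ spans $W$ and contains no line, so it is free of rank $h$.

\begin{lemma}\label{lem-onevar}
For every Lubin--Tate map $\iota:\bbH_h\to\bbH^s$ and every $l\geq1$ we have
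\[ \iota\big((W\cap\bbD_0)+\bbD_l\big)\succ_{1/(p^hl)}\iota(\bbD_0). \]
\end{lemma}
\begin{proof}
Put $q=p^h$ and $\Gamma=W\cap\bbD_0$. We must show $v_{\Gamma+\bbD_l}(f)\leq ql\,v_{\bbD_0}(f)$ for $f=P\circ\iota$. Approximating $f$ uniformly on $\bbD_0$ and raising it to a $p$-power, we may assume that $0\neq f\in o_C[x]$. Let $\gamma\geq0$ be the least valuation of its coefficients and let $\alpha$ run through its roots in $\frm_C$, with multiplicity. Then
\[ v_{\bbD_0}(f)=\gamma+\sum_\alpha\min(v(\alpha),1),\qquad v_{z+\bbD_l}(f)=\gamma+\sum_\alpha\min(v(z-\alpha),q^l), \]
where $z-\alpha$ is the difference in $C$. We average the second expression over $z\in\Gamma$ for the Haar probability measure. If $v(\alpha)<1$, then $v(z-\alpha)=v(\alpha)$. Otherwise the set of $z$ with $v(z-\alpha)\geq q^i$ is empty or a coset of $\Gamma\cap\bbD_i=p^i\Gamma$, and so has measure at most $q^{-i}$. The mean of $\min(v(z-\alpha),q^l)$ is then at most
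\[ 1+\sum_{i=0}^{l-1}(q^{i+1}-q^i)q^{-i}\leq ql. \]
So the average of $v_{z+\bbD_l}(f)$ is at most $ql\,v_{\bbD_0}(f)$.
\end{proof}
\end{para}

\begin{para}
We call a subset of $\bbH^s=H^0(X,\cO(1)^s)$ {\it non-degenerate} if it spans the generic fibre of $\cO(1)^s$ over $\cK$.

\begin{lemma}\label{lem-chain}
Let $W\subset\bbH^s$ be a non-degenerate subspace. There are Lubin--Tate maps $\iota_i:\bbH_{h_i}\to\bbH^s$, $1\leq i\leq s$, with the following property. If $H_0=W$ and $H_i=H_{i-1}+\iota_i(\bbH_{h_i})$, then $\iota_i^{-1}(H_{i-1})$ has dimension at least $h_i$ for all $i$, and $H_s=\bbH^s$.
\end{lemma}
\begin{proof}
Let first $\cF$ be a bundle with positive slopes and $\cF'\subset\cF$ a subsheaf of colength one. Each non-zero quotient bundle of $\cF'$ has colength at most one in a quotient bundle of $\cF$, and so has degree $\geq0$. Hence $\cF'$ has non-negative slopes, and $H^0(\cF)\to H^0(\cF/\cF')$ is onto by (F2). In particular, $\cF$ is generated by its sections.

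We may assume $\dim W=s$. Then $\cE_0=W\otimes\cO$ has colength $s$ in $\cO(1)^s$. Choose a chain $\cE_0\subset\cE_1\subset\dots\subset\cE_s=\cO(1)^s$ with steps of colength one. Each $\cE_i$ is generically generated by its sections and so has non-negative slopes. Write $\cE_i=\cE^+\oplus\cO^a$, where $\cE^+$ has positive slopes. If $\cE^+$ were contained in $\cE_{i-1}$, the latter would have a quotient bundle of degree $-1$. So $\cE^+$ maps onto $\cE_i/\cE_{i-1}$.

For large $h=h_i$ the bundle $\cO(-1/h)\otimes\cE^+$ has positive slopes and is therefore generated by its sections. So there is $\iota_i:\cO(1/h)\to\cE_i$ whose composite with the projection to $\cE_i/\cE_{i-1}$ is non-zero. The kernel of this composite has rank $h$, degree zero and non-negative slopes, so it is isomorphic to $\cO^h$. Thus $\iota_i^{-1}(H^0(\cE_{i-1}))$ has dimension $h$, and $\bbH_h$ maps onto $H^0(\cE_i/\cE_{i-1})$. By induction $H_i=H^0(\cE_i)$.
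\end{proof}

The following proposition is the Schwarz lemma mentioned in the introduction. Its point is that the constant decays only polynomially in $l$.

\begin{prop}\label{prop-schwarz}
Let $\Gamma\subset\bbH^s$ be a non-degenerate $\Zp$-submodule. There is $0<\kappa\leq1$ such that
\[ \Gamma+\bbB_l\succ_{\kappa l^{-2s}}\bbB_0\qquad\text{for all }l\geq1. \]
\end{prop}
\begin{proof}
Let $\iota_1,\dots,\iota_s$ be given by Lemma \ref{lem-chain} for $W=\Qp\Gamma$, and let $\iota_{s+1},\dots,\iota_{2s}$ be the coordinate inclusions $\bbH\to\bbH^s$, with $h_i=1$. Put $Y_0=\Gamma$ and $Y_i=Y_{i-1}+\iota_i(\bbD_0)$. For each $i$ there is a subspace $W_i\subset\bbH_{h_i}$ of dimension $h_i$ with $\iota_i(W_i)\subseteq\Qp Y_{i-1}$. This remains true if the maps are multiplied by powers of $p$. Doing so for $i=1,2,\dots$ in turn, we arrange that
\[ \iota_i(W_i\cap\bbD_0)\subseteq Y_{i-1}\qquad\text{and}\qquad\iota_i(\bbD_0)\subseteq\bbB_0. \]
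Then $\iota_i(\bbD_l)\subseteq\bbB_l$, and Lemma \ref{lem-onevar} gives
\[ Y_{i-1}+\bbB_l=Y_{i-1}+\bbB_l+\iota_i\big((W_i\cap\bbD_0)+\bbD_l\big)\succ_{1/(p^{h_i}l)}Y_i+\bbB_l. \]
Finally, $Y_{2s}$ contains $\bbB_c$ for some $c\geq0$, and $\bbB_c\succ_{p^{-c}}\bbB_0$ by (\ref{equ-gauss}).
\end{proof}
\end{para}

\section{The support of an Iwasawa module}\label{sect-supp}

We use the notation of \ref{para-iw} and assume that $k$ is algebraically closed. The Lie algebra $\frg=\frh\otimes\Qp$ is arbitrary in this section. Let $M\neq0$ be a finitely generated $\Lambda$-module of dimension $\delta$.

\begin{para}
For $a\in\Lambda$ put
\[ w(a)=\sup\{t\geq0: a\,\frm^iM\subseteq\frm^{i+t}M\text{ for all }i\geq0\}. \]
We have $w(a+a')\geq\min(w(a),w(a'))$ and $w(aa')\geq w(a)+w(a')$. Moreover, $w\geq t$ on $\frm^t$, and $w$ is invariant under conjugation by $G$.

Let $R=k[\frh]$ be the group algebra of the abstract additive group $\frh$, with $G$ acting through $\Ad$, and put $x_i=[u_i]-1$. For $P=\sum c_u[u]\in R$ define
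\[ P^{(j)}=\sum c_u^{p^j}\exp(p^ju)\in\Lambda. \]
The map $P\mapsto P^{(j)}$ is additive and $G$-equivariant, and by \ref{para-iw}
\begin{equation}\label{equ-mult}
(PQ)^{(j)}\equiv P^{(j)}Q^{(j)}\bmod\frm^{p^{2j}},\qquad (P^p)^{(j)}=P^{(j+1)},\qquad x_i^{(j)}=b_i^{p^j}.
\end{equation}

\begin{lemma}\label{lem-nu}
The limit $\nu(P)=\lim_jp^{-j}w(P^{(j)})$ exists in $[0,\infty]$, and for all $j$
\[ \nu(P)\geq\min\big(p^{-j}w(P^{(j)}),\,p^{j-1}\big). \]
The function $\exp(-\nu)$ is a $G$-invariant, non-archimedean, submultiplicative seminorm on $R$. We have $\nu=0$ on $k^\times$, $\nu(P^p)=p\nu(P)$, and $\nu([u]-1)\geq1$ for all $u\in\frh$.
\end{lemma}
\begin{proof}
Put $a_j=p^{-j}w(P^{(j)})$. By (\ref{equ-mult}) we have $P^{(j+1)}\equiv(P^{(j)})^p$ modulo $\frm^{p^{2j}}$, so $a_{j+1}\geq\min(a_j,p^{j-1})$. Hence $a_i\geq\min(a_j,p^{j-1})$ for all $i\geq j$. This gives $\liminf a_j\geq\limsup a_j$ and the displayed inequality. The other assertions follow from (\ref{equ-mult}) and the properties of $w$ by passing to the limit.
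\end{proof}
\end{para}

\begin{para}
A {\it point $\xi$ of the support of $M$} consists of a field $C\supset k$ as in \ref{para-ff} and a $k$-algebra homomorphism $R\to C$, written $P\mapsto P(\xi)$, such that
\[ v(P(\xi))\geq\nu(P)\qquad\text{for all }P\in R. \]
The support is stable under $G$. We write $\xi(u)=([u]-1)(\xi)$. Since $v(\xi(u))\geq1$ for all $u$, this is a continuous homomorphism $\frh\to\bbH$, and it extends to a linear map $\frg\to H^0(X,\cO(1))$. After trivializing $\cO(1)$ at the generic point, $\xi$ becomes a linear form on $\frg\otimes\cK$. We let $\rk\xi$ be the rank of the alternating form $\xi([\cdot,\cdot])$ on $\frg\otimes\cK$, that is, the dimension of the coadjoint orbit of $\xi$.

\begin{lemma}\label{lem-point}
Let $\frp\subset k[T_1,\dots,T_d]$ be a homogeneous prime ideal containing the annihilator of $\gr M$. There is a point $\xi$ of the support such that
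\[ v\big(\varphi(\xi(u_1),\dots,\xi(u_d))\big)=\deg\varphi\qquad\text{for all homogeneous }\varphi\notin\frp. \]
\end{lemma}
\begin{proof}
Let $\varphi\notin\frp$ be homogeneous of degree $e$ and put $P_\varphi=\varphi(x_1,\dots,x_d)$. For $p^j>e$ the element $P_\varphi^{(j)}$ lies in $\frm^{ep^j}$ and has symbol $\varphi^{p^j}$, by (\ref{equ-mult}). This symbol does not kill $\gr M$. Hence $w(P_\varphi^{(j)})=ep^j$ and $\nu(P_\varphi)=e$.

The multiplicative seminorms on $R$ bounded by $\exp(-\nu)$ form a compact space. Since $\nu(P^p)=p\nu(P)$, the spectral radius formula says that their maximum at any $P$ is $\exp(-\nu(P))$ (\cite{Ber}, Thm. 1.2.1 and 1.3.1). So the set $S_\varphi$ of those seminorms which take the value $\exp(-\deg\varphi)$ at $P_\varphi$ is closed and non-empty. We have $S_{\varphi\psi}=S_\varphi\cap S_\psi$, so the $S_\varphi$ have a common point. We take for $C$ a suitable extension of its residue field.
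\end{proof}

\begin{lemma}\label{lem-small}
There is a constant $c_2$ with the following property. For all large $j$, every $k$-subspace of $R$ of dimension greater than $c_2\,p^{2j\delta}$ contains an element $P\neq0$ with $\nu(P^2)\geq p^{j-1}$.
\end{lemma}
\begin{proof}
Put $N=p^{2j}$ and $V=M/\frm^NM$, so that $\dim_kV\leq c_2p^{2j\delta}$ by (\ref{equ-growth}). By (\ref{equ-mult}) the commutative ring $R$ acts on $V$ through $P\mapsto P^{(j)}$, semilinearly for an automorphism of $k$. Choose $y\in V$ with $\dim_kRy$ maximal. The given subspace contains an element $P\neq0$ with $Py=0$.

We claim that $PV\subseteq Ry$. Suppose that $Py'\notin Ry$, and let $Q_1y,\dots,Q_my$ be a basis of $Ry$. The vectors
\[ Q_1(y+\lambda y'),\ \dots,\ Q_m(y+\lambda y'),\ Py' \]
are independent for $\lambda=0$, hence for some $\lambda\in k^\times$. They then all lie in $R(y+\lambda y')$, contrary to the choice of $y$. The claim follows, and gives $P^2V\subseteq RPy=0$. So $a=(P^2)^{(j)}$ satisfies $aM\subseteq\frm^NM$.

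It remains to estimate $w(a)$. Let $i\geq0$ and $n=\max(0,\lfloor i/p^j\rfloor-d)$. Every monomial of degree $\geq i$ in $\gr\Lambda$ is divisible by a product of $n$ factors $T_l^{p^j}$. By completeness $\frm^i\subseteq\sum B\Lambda$, where $B$ runs through the products of $n$ factors $b_l^{p^j}$. Each such factor commutes with $a$ modulo $\frm^N$, by (\ref{equ-mult}). Hence
\[ aBM\subseteq BaM+\frm^{N+(n-1)p^j}M\subseteq\frm^{N+(n-1)p^j}M. \]
Since $(n-1)p^j\geq i-(d+2)p^j$, we obtain $p^{-j}w(a)\geq p^j-d-2$. For large $j$ this is at least $p^{j-1}$, and Lemma \ref{lem-nu} concludes the proof.
\end{proof}
\end{para}

\begin{para}
We can now prove the Bernstein inequality.

\begin{thm}\label{thm-bernstein}
Every point $\xi$ of the support of $M$ satisfies $\rk\xi\leq2\dim M$.
\end{thm}
\begin{proof}
Let $s=\rk\xi>0$. We number the basis of $\frh$ so that the linear forms $\xi([\,\cdot,u_i])$, $1\leq i\leq s$, are independent over $\cK$. Define maps $\gamma:\frh\to\bbH^s$ and $\Phi:G\to\bbH^s$ by
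\[ \gamma(z)=\big(\xi([z,u_i])\big)_{i\leq s},\qquad\Phi(g)=\big(\xi(\Ad(g)u_i)\big)_{i\leq s}. \]
Then $\Gamma=\gamma(\frh)$ is non-degenerate. Fix $l\geq1$, let $\theta=\kappa l^{-2s}$ be the constant of Prop. \ref{prop-schwarz}, and put $Y=\Phi(G_l)$.

For $g\in G_l$, $j\geq l$ and $z,u\in\frh$ we have
\[ \Ad(g\exp(p^jz))u\equiv\Ad(g)u+p^j[z,u]\bmod p^{j+l}\frh. \]
Hence $\Phi(g)+p^j\gamma(z)\in Y+\bbB_{j+l}$, and so
\[ Y+\bbB_{j+l}=Y+p^j(\Gamma+\bbB_l)\succ_\theta Y+\bbB_j\qquad(j\geq l). \]
By iteration we obtain, for all $n\geq1$,
\begin{equation}\label{equ-iterate}
Y+\bbB_{nl}\succ_{\theta^{n-1}}\Phi(1)+\bbB_l.
\end{equation}

Let $n$ be large and $j=nl$. We apply Lemma \ref{lem-small} to the polynomials of bounded degree in $x_1,\dots,x_s$. It gives a polynomial $0\neq P\in k[x_1,\dots,x_s]$ of degree $O(p^{2j\delta/s})$ with $\nu(P^2)\geq p^{j-1}$. As the support is $G$-stable, $v_Y(P)\geq p^{j-1}/2$. As $P$ has coefficients in $o_C$, the same bound holds on $Y+\bbB_j$. On the other hand, a translation does not change the homogeneous part of top degree of $P$, whose non-zero coefficients are units. So (\ref{equ-gauss}) gives $v_{\Phi(1)+\bbB_l}(P)\leq p^l\deg P$. With (\ref{equ-iterate}) we arrive at
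\[ \tfrac12\,\theta^{n-1}p^{nl-1}\leq p^l\deg P=O\big(p^l\,p^{2nl\delta/s}\big). \]
Taking $n$-th roots and letting $n\to\infty$ gives $\kappa l^{-2s}p^l\leq p^{2l\delta/s}$. Taking $l$-th roots and letting $l\to\infty$ gives $s\leq2\delta$.
\end{proof}
\end{para}

\section{Dimension bounds}

In this section the Lie algebra $\frg=\frz\oplus\frg'$ of $G$ is reductive with $\frg'\neq0$. We say that a module or representation {\it has a central character} if $\exp$ of some small lattice in $\frz$ acts on it by scalars. If $\frg$ is semisimple, this is no condition.

\begin{para}
We begin with the locally analytic case.

\begin{thm}\label{thm-la}
Let $G$ be a locally $L$-analytic group and $M$ a coadmissible $D(G,K)$-module with a central character. If $\dim M\geq1$, then $\dim M\geq r(\frg)$. If $G$ is compact, there is such a module of dimension exactly $r(\frg)$.
\end{thm}
\begin{proof}
By \ref{para-dist} we may shrink $G$ and assume that $\frg'$ splits over $K$. For large $m$ we have $\dim M=\dim M_m$, and Prop. \ref{prop-env} applies to $M_m$. This proves the inequality.

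For the second assertion we may again enlarge $K$ and shrink $G$, since restriction of scalars and induction from a subgroup of finite index preserve dimensions. There is then a highest weight module $Y$ over $U=U(\frg_K)$ of Gelfand--Kirillov dimension $r=r(\frg)$, with $\frz Y=0$. To find one, take a simple factor with the same value of $r$. In type $A$ use a parabolic Verma module for projective space. Otherwise use a simple highest weight module whose annihilator is the Joseph ideal (\cite{Jo76} and \cite{Jan}, chap. 7 and 10).

The module $M=D(G,K)\otimes_UY$ is finitely presented, hence coadmissible (compare \cite{SS}). The ring $\widehat U_m=\widehat{U(p^m\frh_0)}_K$ is flat over $U$, and $D_m$ is free over $\widehat U_m$. So $j(M_m)\geq j(Y)=d-r$, that is, $\dim M\leq r$. Under a sufficiently small multiple of a Chevalley lattice, the highest weight vector generates a lattice in $Y$ which is free over $o_K$. So $Y$ embeds into a Banach space which is a $\widehat U_m$-module for large $m$. Hence $\widehat U_m\otimes_UY$, and with it $M_m$, is an infinite-dimensional vector space. Thus $\dim M\geq1$, and $\dim M=r$ by the first part.
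\end{proof}
\end{para}

\begin{para}
From now on $G$ is a group over $\Qp$ and $k$ is any field of characteristic $p$.

\begin{thm}\label{thm-modp}
Let $G$ be compact and let $M$ be a finitely generated $k[[G]]$-module with a central character. If $M$ is infinite-dimensional over $k$, then $\dim M\geq r^\flat(\frg)$.
\end{thm}
\begin{proof}
We may place ourselves in the situation of section \ref{sect-supp}, with $\frh=\frz_0\oplus\frh'$ and a basis adapted to this decomposition. The group $\exp\frz_0$ acts by scalars on $M$ and trivially on $M/\frm M$, hence trivially on $M$. So the central variables $T_i$ kill $\gr M$, and every point of the support vanishes on $\frz$.

Let $\frp$ be a minimal prime of $\gr M$ of dimension $\delta=\dim M\geq1$. It omits some $T_i$, so the point $\xi$ of Lemma \ref{lem-point} is non-zero on some simple factor $\frg_a$ of $\frg'$. By (F1), $\cK_a=F_a\otimes_{\Qp}\cK$ is a field, and $\frg_a\otimes_{\Qp}\cK$ is absolutely simple over $\cK_a$. The Killing form identifies the restriction of $\xi$ with a non-zero element of this algebra, and the radical of $\xi([\cdot,\cdot])$ with its centralizer. The latter has codimension at least $2r(\frg_a)$ over $\cK_a$. Hence $\rk\xi\geq2[F_a:\Qp]\,r(\frg_a)$, and we conclude by Thm. \ref{thm-bernstein}.
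\end{proof}

In the symplectic case there are too few points of minimal rank to carry a module, unless the degree of the field is even.

\begin{thm}\label{thm-sp}
In the situation of Thm. \ref{thm-modp} suppose that $\frg'=\mathfrak{sp}_{2n}(F)$ with $n\geq2$, and put $f=[F:\Qp]$. Then either $\dim M\geq(2n-1)f$, or $f$ is even and $\dim M=nf$.
\end{thm}
\begin{proof}
Let $\delta$, $\frp$ and $\xi$ be as in the preceding proof and suppose that $\delta<(2n-1)f$. Using the trace form we regard $\xi$ as a non-zero section of ${\rm Sym}^2(F^{2n})\otimes_F\cO_F(f)$ on $X_F$. By Thm. \ref{thm-bernstein} its orbit over the function field of $X_F$ has dimension less than $4n-2$. So it is generically a tensor of rank one, by \ref{para-lie}. The corresponding line extends to a line subbundle $\cO_F(-a)$ of the trivial bundle, and
\[ \xi=\sigma\cdot y^2,\qquad y\in H^0(\cO_F(a))^{2n},\quad \sigma\in H^0(\cO_F(f-2a)),\quad 0\leq2a\leq f. \]
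By (F1) and (F3), the section $\sigma$ and the coordinates of $y$ are products of constants from $F$ and of sections given by at most $m=2na+f-2a$ elements of $\frm_C$ in total. Let $C_0\subset C$ be the algebraic closure of the field which these elements generate over $k$. By functoriality, all $\xi(u_i)$ lie in the closure of $C_0$. Choose $z_i\in C_0$ with $v(z_i-\xi(u_i))>1$.

We may assume that $T_1,\dots,T_\delta$ are algebraically independent modulo $\frp$. By the choice of $\xi$, we have $v(\varphi(z_1,\dots,z_\delta))=\deg\varphi$ for every non-zero homogeneous $\varphi$ over $k$. So $z_1,\dots,z_\delta$ are algebraically independent over $k$. Together with Thm. \ref{thm-modp} this gives
\[ nf\leq\delta\leq m=f+2a(n-1)\leq nf. \]
Hence $\delta=nf$ and $f=2a$.
\end{proof}

\begin{cor}\label{cor-banach}
The conclusions of Thm. \ref{thm-modp} and Thm. \ref{thm-sp} hold for every infinite-dimensional admissible representation with a central character, smooth over $k$ or Banach over $K$, of a not necessarily compact $G$.
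\end{cor}
\begin{proof}
Restrict to a compact open subgroup. In the Banach case, the reduction modulo $\pi$ of an invariant unit ball is admissible, is infinite-dimensional, and has the same canonical dimension (cf. \cite{DPS}, \S3).
\end{proof}
\end{para}

\begin{para}\label{para-sharp}
Let $f=[F:\Qp]$ and let $Z$ be the set of $F$-points of a flag variety of a semisimple group over $F$. The continuous functions on $Z$, with values in $k$ or in $K$, form an admissible representation. Its canonical dimension is the dimension of the $\Qp$-manifold $Z$. Taking projective space for $Z$, we see that the least positive dimension is $(n-1)f$ for ${\rm SL}_n(F)$, and $(2n-1)f$ for ${\rm Sp}_{2n}(F)$ with $f$ odd. By Thm. \ref{thm-la}, the least positive dimensions for locally $\Qp$-analytic representations of the compact open subgroups are $n-1$ and $n$ respectively.

\vskip8pt

Remark: For the other split simple groups over $F$, the least positive dimension in characteristic $p$ and for Banach representations lies between $fr$ and $f$ times the least dimension of a non-trivial flag variety. We do not know its value. In particular, we do not know whether the second alternative in Thm. \ref{thm-sp} occurs.
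\end{para}

\begin{para}
We end with the application to finite length. The argument is that of \cite{Tim}, where the case of dimension at most two is treated. For other finiteness results on ${\rm GL}_2(F)$ see \cite{BHHMS} and \cite{DLLM}.

\begin{cor}
Let $n\geq2$ and let $V$ be an admissible smooth representation of ${\rm GL}_n(F)$ over $k$ with a central character. If $\dim V\leq(n-1)[F:\Qp]$, then $V$ has finite length.
\end{cor}
\begin{proof}
Let $G$ be a small open subgroup as in \ref{para-iw}. The dual $M$ of $V$ is noetherian over $\Lambda$. It is therefore enough to consider a descending chain $M_1\supseteq M_2\supseteq\cdots$ of ${\rm GL}_n(F)$-stable submodules. The multiplicity in dimension $(n-1)[F:\Qp]$ is additive, and by Thm. \ref{thm-modp} it is a positive integer on every infinite-dimensional subquotient. After omitting finitely many terms, all $M_1/M_i$ are thus finite-dimensional. The group ${\rm SL}_n(F)$ acts on them with open kernel, hence trivially. A small central subgroup acts trivially too, and so does $G$. Therefore all $M_i$ contain $\frm M_1$, which has finite codimension in $M_1$, and the chain is stationary.
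\end{proof}
\end{para}

\begin{thebibliography}{BHHMS}

\bibitem[Ard04]{Ard04} K. Ardakov, {\it Krull dimension of Iwasawa algebras}, J. Algebra 280 (2004).

\bibitem[Ard21]{Ard21} K. Ardakov, {\it Equivariant $\mathcal D$-modules on rigid analytic spaces}, Ast\'erisque 423 (2021).

\bibitem[AJ]{AJ} K. Ardakov, C. Johansson, {\it A canonical dimension estimate for non-split semisimple $p$-adic Lie groups}, Represent. Theory 20 (2016); arXiv:1506.02317.

\bibitem[AW]{AW} K. Ardakov, S. Wadsley, {\it On irreducible representations of compact $p$-adic analytic groups}, Ann. of Math. 178 (2013).

\bibitem[Ber]{Ber} V. Berkovich, {\it Spectral theory and analytic geometry over non-Archimedean fields}, Amer. Math. Soc., 1990.

\bibitem[BS]{BS} M. Bre\v sar, P. \v Semrl, {\it On locally linearly dependent operators and derivations}, Trans. Amer. Math. Soc. 351 (1999).

\bibitem[BHHMS]{BHHMS} C. Breuil, F. Herzig, Y. Hu, S. Morra, B. Schraen, {\it Finite length for unramified ${\rm GL}_2$}, arXiv:2501.03644.

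\bibitem[CM]{CM} D. Collingwood, W. McGovern, {\it Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, {\it Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[DPS]{DPS} G. Dospinescu, V. Pa\v sk\=unas, B. Schraen, {\it Gelfand--Kirillov dimension and the $p$-adic Jacquet--Langlands correspondence}, J. reine angew. Math. 801 (2023).

\bibitem[DLLM]{DLLM} A. Dotto, D. Le, B. V. Le Hung, S. Morra, {\it A note on finite length for ${\rm GL}_2$}, arXiv:2611.20896.

\bibitem[FF]{FF} L. Fargues, J.-M. Fontaine, {\it Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique}, Ast\'erisque 406 (2018).

\bibitem[FS]{FS} L. Fargues, P. Scholze, {\it Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[How]{How} R. Howe, {\it Kirillov theory for compact $p$-adic groups}, Pacific J. Math. 73 (1977).

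\bibitem[Jan]{Jan} J. C. Jantzen, {\it Einh\"ullende Algebren halbeinfacher Lie-Algebren}, Springer, 1983.

\bibitem[Jo74]{Jo74} A. Joseph, {\it Minimal realizations and spectrum generating algebras}, Comm. Math. Phys. 36 (1974).

\bibitem[Jo76]{Jo76} A. Joseph, {\it The minimal orbit in a simple Lie algebra and its associated maximal ideal}, Ann. Sci. \'Ecole Norm. Sup. 9 (1976).

\bibitem[KL]{KL} G. Krause, T. Lenagan, {\it Growth of algebras and Gelfand--Kirillov dimension}, rev. ed., Amer. Math. Soc., 2000.

\bibitem[Rob]{Rob} P. Robba, {\it Lemmes de Schwarz et lemmes d'approximations $p$-adiques en plusieurs variables}, Invent. Math. 48 (1978).

\bibitem[Sch]{Sch} T. Schmidt, {\it On locally analytic Beilinson--Bernstein localization and the canonical dimension}, Math. Z. 275 (2013); arXiv:1108.1539.

\bibitem[SS]{SS} T. Schmidt, M. Strauch, {\it Dimensions of some locally analytic representations}, Represent. Theory 20 (2016).

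\bibitem[ST]{ST} P. Schneider, J. Teitelbaum, {\it Algebras of $p$-adic distributions and admissible representations}, Invent. Math. 153 (2003).

\bibitem[Smi]{Smi} S. P. Smith, {\it Krull dimension of factor rings of the enveloping algebra of a semisimple Lie algebra}, Math. Proc. Cambridge Philos. Soc. 93 (1983).

\bibitem[Sor]{Sor} R. Sorgdrager, {\it Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for ${\rm GL}_2$ and quaternion units}, arXiv:2602.08856.

\bibitem[Tim]{Tim} J. Timmins, {\it The canonical dimension of modules for Iwasawa algebras}, arXiv:2306.09696.

\bibitem[Zha]{Zha} J. Zhao, {\it Ramified tori and Gelfand--Kirillov dimension of mod $p$ representations}, with an appendix by Y. Hu, arXiv:2611.04350.

\end{thebibliography}

\end{document}
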